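\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{remark}{Remark}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\cset}{\mathcal{C}}
\newcommand{\aset}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\MP}{{\sf Minimum Planarization}}
\newcommand{\MPS}{{\sf Maximum Planar Subgraph}}

\begin{document}
\title{On Planarizing Graphs That Are Close to Planar}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \MP\ problem, the goal is to make an edge-weighted graph $G=(V,E)$ planar by deleting edges of least total weight. \MPS\ is the same problem, measured by the weight that is kept. The published guarantees for the first problem deteriorate with the size or the maximum degree of $G$, and those for the second are below $1/2$. None of them finds a planar subgraph with most of the edges of a general graph, even if a planar subgraph with $99\%$ of the edges exists.

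For every fixed $\eps>0$, we give a randomized polynomial-time algorithm that planarizes any graph by deleting weight at most $14\cdot\opt+\eps\cdot w(E)$. Degrees and weights are arbitrary. Thus, if a planar subgraph carries a $1-\delta$ fraction of the weight, we find one that carries a $1-14\delta-\eps$ fraction. The result extends to every proper minor-closed class, with a constant that depends only on the class. The subgraph that we find also has bounded treewidth, so Baker's technique tolerates adversarial edge noise at a cost linear in the noise.

We complement this by showing that \MPS\ is NP-hard to approximate within $1-\frac1{2e}+\eps\approx 0.816$, even in unweighted bipartite graphs. Previously only APX-hardness was known.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an $n$-vertex graph with positive edge weights $w$. A set $F\subseteq E$ is \emph{planarizing} if $G\setminus F$ is planar. The \MP\ problem asks for a planarizing set of minimum weight, which we denote by $\opt(G)$. The \MPS\ problem asks for a planar subgraph of maximum weight. The two problems have the same optimal solutions, but their approximation guarantees are incomparable.

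Planarization is the first step of the standard method for drawing a graph with few crossings. Chuzhoy, Makarychev and Sidiropoulos~\cite{CMS} gave this method a general guarantee: in a graph with maximum degree $\Delta$ and crossing number $\mathsf{cr}$, a planarizing set of size $k$ leads to a drawing with $O(\Delta^3k(\mathsf{cr}+k))$ crossings. They also gave an $O(\Delta\sqrt{n\log n})$-approximation for unweighted \MP. Kawarabayashi and Sidiropoulos later obtained a polylogarithmic approximation for the vertex-deletion version in quasi-polynomial time~\cite{KS17}, and a $\mathrm{poly}(\Delta\log n)$-approximation for the edge version in polynomial time~\cite{KS19}. The subpolynomial approximation for the crossing number of low-degree graphs~\cite{CMT,CT} builds on this line of work.

For \MPS, C\u{a}linescu, Fernandes, Finkler and Karloff~\cite{CFFK} achieved the ratio $4/9$ in unweighted graphs, which C\u{a}linescu and Uniyal~\cite{CU} improved to $4/9+1/747$. With weights, the best published ratio is $25/72$~\cite{CFKZ}. On the negative side, both problems are APX-hard~\cite{CFFK}.

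These results leave a basic question open. Suppose that deleting a small constant fraction of the edges makes $G$ planar. Can we efficiently find a small fraction of the edges whose deletion does so? A ratio for \MP\ that grows with $n$ or $\Delta$ is then no better than deleting everything, and the algorithms for \MPS\ promise to keep fewer than half of the edges. In this paper we answer the question positively, with a loss that is linear in the distance to planarity.

\subsection{Our Results}

Our main result is a constant-factor approximation for \MP, up to an arbitrarily small fraction of the total weight.

\begin{theorem}\label{thm:planar}
For every fixed $\eps>0$, there is a randomized polynomial-time algorithm that, given an edge-weighted graph $G=(V,E)$, returns a planarizing set. With high probability, the weight of this set is at most $14\cdot\opt(G)+\eps\cdot w(E)$.
\end{theorem}

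\begin{corollary}\label{cor:mps}
For every fixed $\eps>0$, if $G$ has a planar subgraph of weight $(1-\delta)w(E)$, then we can efficiently find, with high probability, a planar subgraph of weight at least $(1-14\delta-\eps)w(E)$.
\end{corollary}

Theorem~\ref{thm:planar} is a special case of a result on minor-closed classes. Throughout, such a class is assumed to contain all edgeless graphs and to exclude some graph. We write $\opt_{\cset}(G)$ for the minimum weight of an edge set $S$ with $G\setminus S\in\cset$.

\begin{theorem}\label{thm:main}
For every minor-closed class $\cset$ there is a constant $c$ with the following property. For every $\eps>0$, there are a constant $\tau$ and a randomized polynomial-time algorithm that, given an edge-weighted graph $G=(V,E)$, returns a set $F\subseteq E$ such that $G\setminus F$ belongs to $\cset$ and has treewidth at most $\tau$, and with high probability
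\[
w(F)\le c\cdot\opt_{\cset}(G)+\eps\cdot w(E).
\]
For the class of planar graphs, one can take $c=14$.
\end{theorem}

The constant $c$ does not depend on $\eps$. When $G\in\cset$, the theorem recovers the decomposition behind Baker's technique~\cite{Baker,DeVos}. In general, it says that this decomposition survives the addition of arbitrary unknown edges, at a cost proportional to their weight. For example, dynamic programming on $G\setminus F$ gives the following.

\begin{corollary}\label{cor:csp}
Fix $\cset$ and $\eps>0$. Given a weighted binary constraint satisfaction problem with constraint graph $G$, we can efficiently find, with high probability, an assignment whose satisfied weight is within $c\cdot\opt_{\cset}(G)+\eps\cdot w(E)$ of the maximum.
\end{corollary}

Our second result shows that the picture changes when $G$ is far from planar.

\begin{theorem}\label{thm:hard}
For every $\eps>0$, it is NP-hard to approximate \MPS\ within a factor of $1-\frac{1}{2e}+\eps$, even in unweighted bipartite graphs.
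\end{theorem}

The same reduction shows that a loss linear in $\delta$ cannot be avoided in Corollary~\ref{cor:mps}; see Remark~\ref{rem:linear}.

\begin{remark}
We do not obtain a purely multiplicative constant-factor approximation for \MP. When $\opt(G)=o(w(E))$, the additive term in Theorem~\ref{thm:planar} dominates, and so we do not improve the known ratios for the crossing number. Also, the exponent of the running time grows rapidly with $1/\eps$.
\end{remark}

\subsection{Our Techniques}

We outline the proof of Theorem~\ref{thm:planar}. Let $S$ be an optimal planarizing set. As in~\cite{CMS}, we apply a decomposition theorem to the unknown graph $G\setminus S$, and then search for a comparable decomposition of $G$. If degrees and weights are bounded, then deleting $S$ and an $\eps$ fraction of the other edges leaves components of constant size, and such a partition can be found approximately. In general this fails, as the graph $K_{2,n}$ shows. Pieces must be allowed to stay attached to vertices of much larger degree, which we call \emph{hubs}. The hubs form pieces with hubs of their own, and the number of levels is unbounded.

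We group the vertices into levels by weighted degree, and delete a small amount of weight so that distinct levels are far apart. We then process the levels from the bottom up. In round $j$ we cut the first $j$ levels into clusters, each having a bounded number of vertices of level $j$ and at most two hubs. This is an instance of uniform metric labeling, which has a $2$-approximation. After the last round the treewidth is bounded, and we finish by dynamic programming.

The difficulty is that each round may cost about $w(S)$. A few edges of $S$ deep inside a cluster can disconnect its two hubs, and can thereby be useful at every later level. The algorithm may overlook these edges, and pay for a different repair in each round. We use two ideas to prevent this.

First, we compare a round with a hybrid of our own cut and $S$. If a cluster $K$ accounts for weight $f_K$ of our cut and for weight $s_K$ of $S$, then the round costs only $O(\sum_K\min\{s_K,f_K\})$, plus a small error. Second, there are only three essentially different ways to planarize a cluster with two hubs, and we can compute the cheapest edge set $B$ for each. We delete each such $B$ with probability proportional to $f_K/w(B)$. This costs $O(f_K)$ in expectation. One of the three sets can replace the part of $S$ inside the cluster, so the optimum decreases by $\Omega(\min\{s_K,f_K\})$ in expectation. The costs of the rounds therefore telescope.

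For Theorem~\ref{thm:hard}, we construct a graph in which almost all vertices are \emph{clients}, adjacent only to a small set of hubs. A client can always keep one edge. It can keep two only by attaching to a pair of hubs, and the pairs in use must form a planar graph. We make the choice of these pairs an instance of Maximum Coverage.

\subsection{Other Related Work}

\textbf{Noisy minor-free graphs.} Magen and Moharrami~\cite{MM} introduced the study of approximation schemes on minor-free graphs with a few added edges or vertices. For edge noise, Bansal, Reichman and Umboh~\cite{BRU} gave algorithms that lose a factor of $O(\log n\log\log n)$ on the noise. Corollary~\ref{cor:csp} loses a constant.

\textbf{Deletion to bounded treewidth.} The two works closest to ours concern this problem. Gupta, Lee, Li, Manurangsi and W\l odarczyk~\cite{GLLMW} treat vertex deletion, and edge deletion in graphs of bounded degree. Our use of a labeling problem to cut a graph into small pieces follows their approach to edge separators. W\l odarczyk~\cite{Wlo} gave a constant-factor approximation for weighted deletion to treewidth $\eta$. We borrow from that work the use of a short exhaustive list of solutions for a piece with a small boundary, and the idea of sampling a solution with probability inversely proportional to its weight. That result does not imply Theorem~\ref{thm:planar}. Its ratio $C(\eta)$ grows quickly with $\eta$, and it multiplies the cost $O(w(E)/\eta)$ of reducing the treewidth of the planar part.

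\medskip\noindent\textbf{Organization.} Section~\ref{sec:prelims} collects notation and tools. We prove Theorem~\ref{thm:main} in Section~\ref{sec:alg}, and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}. The proof of one standard lemma appears in the Appendix.

\section{Preliminaries}\label{sec:prelims}

Graphs are simple, and weights are positive rationals. We fix a minor-closed class $\cset$ and abbreviate $\opt_{\cset}$ to $\opt$. Deleting edges never increases $\opt$. An algorithm is \emph{efficient} if it runs in polynomial time for fixed $\cset$ and $\eps$.

Let $h\geq 1$ be an integer such that every bipartite graph in $\cset$ with $\nu$ vertices has at most $h\nu$ edges. Such an $h$ exists by Mader's theorem~\cite{Mader}, and for planar graphs we take $h=2$. We use the following known results.

\begin{theorem}[DeVos et al.~\cite{DeVos}]\label{thm:devos}
For every $k\ge2$ there is an integer $b$ such that the edges of every graph in $\cset$ can be partitioned into $k$ classes, so that deleting any one class leaves a graph of treewidth less than $b$.
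\end{theorem}

In \emph{uniform metric labeling}, we are given an edge-weighted graph, a list of labels, and a nonnegative, possibly infinite, cost for assigning each label to each vertex. The cost of a labeling is its total assignment cost, plus the weight of the edges whose ends receive different labels.

\begin{theorem}[Kleinberg and Tardos~\cite{KT}]\label{thm:kt}
Uniform metric labeling has a polynomial-time $2$-approximation algorithm.
\end{theorem}

\begin{theorem}[Arnborg, Lagergren and Seese~\cite{ALS}]\label{thm:als}
For a fixed property of edge sets that is expressible in monadic second-order logic, a minimum-weight edge set with the property can be found in polynomial time in graphs of bounded treewidth.
\end{theorem}

Membership in $\cset$ is expressible in this logic, since $\cset$ has finitely many excluded minors~\cite{RS}. We also need two standard lemmas.

\begin{lemma}\label{lem:ep}
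Let $J$ be a graph of treewidth less than $b$, and consider a family of connected vertex sets of $J$ in which at most $p$ members are pairwise disjoint. Then some set of at most $bp$ vertices meets every member.
\end{lemma}
\begin{proof}
In a tree decomposition, the bags that meet a given member form a subtree. Disjoint subtrees come from disjoint members. A family of subtrees of a tree, with at most $p$ of them pairwise disjoint, can be hit by at most $p$ nodes. Take the union of the bags of these nodes.
\end{proof}

\paragraph{Exhaustive Families.} Let $\Gamma$ be a graph and let $N$ be an independent set of its vertices. A \emph{context} for $(\Gamma,N)$ is a graph $M$ with $V(M)\cap V(\Gamma)=N$. A family of edge sets of $\Gamma$ is \emph{exhaustive} if, for every $S\subseteq E(\Gamma)$ with $\Gamma\setminus S\in\cset$, it contains a set $B$ such that $w(B)\le w(S)$ and, for every context $M$,
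\[
(\Gamma\setminus S)\cup M\in\cset\quad\Longrightarrow\quad(\Gamma\setminus B)\cup M\in\cset .
\]
We say that $B$ \emph{replaces} $S$.

\begin{lemma}\label{lem:exh}
There is an integer $q\geq 1$, depending only on $\cset$ and $h$, with the following property. For every fixed $\tau$, given $(\Gamma,N)$ with $|N|\le h$ and $\Gamma$ of treewidth at most $\tau$, we can efficiently compute an exhaustive family of at most $q$ sets. For planar graphs and $h=2$, we can take $q=3$.
\end{lemma}

The proof appears in the Appendix. It is essential that $q$ does not depend on $\tau$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:alg}

Let $W=w(E)$, and assume that $\eps<1$. We choose constants in the following order:
\[
c=2(2q+1),\qquad k=\left\lceil\frac{6c+2}{\eps}\right\rceil,\qquad b\text{ from Theorem~\ref{thm:devos}},\qquad R=2h^2bk,\qquad t=hbkR^k .
\]
For planar graphs, $c=14$. We first prove the bound on $w(F)$ in expectation.

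\subsection{Levels and Clusters}

Let $d(v)$ be the total weight of the edges incident on $v$ in the input graph $G$. These values are never updated. For a vertex set $A$, let $d(A)=\sum_{v\in A}d(v)$. The \emph{band} of a vertex with $d(v)>0$ is $\lfloor\log_Rd(v)\rfloor$.

Choose a residue $\rho$ modulo $k$ such that the vertices whose band is congruent to $\rho$ have total degree at most $2W/k$. Delete all edges incident on these vertices, and call the resulting graph $G_0$. These vertices, and those with $d(v)=0$, remain isolated and play no further role.

For an integer $s$, the vertices whose band lies strictly between $\rho+(s-1)k$ and $\rho+sk$ form a \emph{level}, with \emph{threshold} $R^{\rho+sk}$. Let $V_1,\ldots,V_r$ be the nonempty levels, with thresholds $\theta_1<\cdots<\theta_r$. Put
\[
U_j=V_1\cup\cdots\cup V_j,\qquad Y_j=V_{j+1}\cup\cdots\cup V_r .
\]
Then
\begin{equation}\label{eq:levels}
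\theta_j/R^k\le d(v)<\theta_j\ \text{ for }v\in V_j,\qquad d(v)\ge R\theta_j\ \text{ for }v\in Y_j .
\end{equation}
The thresholds at least double from one level to the next, so
\begin{equation}\label{eq:hubs}
\sum_j\theta_j|Y_j|=\sum_v\ \sum_{j:\,v\in Y_j}\theta_j\le\sum_v\frac{2d(v)}{R}\le\frac{4W}{R}.
\end{equation}

\noindent\textbf{Definition.} Let $G'$ be a spanning subgraph of $G_0$. A \emph{$j$-cluster} of $G'$ is the vertex set $K$ of a connected component of $G'[U_j]$. Its \emph{hubs} are its neighbors in $G'$. They lie in $Y_j$, and we denote their set by $N(K)$. The graph $G'$ is \emph{$j$-separated} if every $j$-cluster has at most $t$ vertices in $V_j$ and at most $h$ hubs. We let $E_K$ be the set of edges of $G'$ with an end in $K$, and $\Gamma_K=(K\cup N(K),E_K)$.

\medskip
A $j$-cluster may have any number of vertices in lower levels. A $j$-separated graph remains $j$-separated when edges are deleted.

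\begin{observation}\label{obs:tw}
If $G'$ is $i$-separated for all $i\le j$, then for every $j$-cluster $K$ the graph $\Gamma_K$ has treewidth less than $t+h$.
\end{observation}
\begin{proof}
For each $i\le j$, create a node for every $i$-cluster $K'\subseteq K$, with the bag $(K'\cap V_i)\cup N(K')$. For $i<j$, its parent is the node of the $(i+1)$-cluster that contains $K'$. Every edge of $E_K$ is covered: if $u$ is an end of lowest level $i$, then both ends lie in the bag of the $i$-cluster of $u$.

If $v\in N(K')$ and $i<j$, then $v$ is in the bag of the parent, either as one of its vertices of level $i+1$ or as one of its hubs. Hence the bags containing $v$ form a subtree. Its top is the root if $v\in N(K)$, and otherwise it is the cluster of $v$ at the level of $v$.
\end{proof}

\subsection{The Algorithm}

The algorithm performs rounds $j=1,\ldots,r$. Round $j$ starts with a graph $G_{j-1}$ that is $i$-separated for all $i<j$. It produces a spanning subgraph $G_j$ that is also $j$-separated. Call an edge set $F'$ \emph{separating} in this round if $G_{j-1}\setminus F'$ is $j$-separated.

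\paragraph{Step 1: Separation.} We compute a separating set $F_j$ whose weight is at most twice the minimum, by applying Theorem~\ref{thm:kt} to $G_{j-1}[U_j]$. The labels are the pairs $(A,N)$ with $A\subseteq V_j$, $|A|\le t$, $N\subseteq Y_j$ and $|N|\le h$. There are $n^{O(t+h)}$ of them. The cost of assigning $(A,N)$ to $v$ is infinite if $v\in V_j\setminus A$. Otherwise it is the weight of the edges from $v$ to $Y_j\setminus N$.

The edges that a finite-cost labeling pays for form a separating set of the same weight. Conversely, given a separating set, we can label each resulting cluster $K$ by $(K\cap V_j,N(K))$, at a cost no greater than the weight of the set. So the algorithm of Theorem~\ref{thm:kt} gives the required set $F_j$, and every edge of $F_j$ has an end in $U_j$.

\medskip
For the rest of the round, \emph{cluster} means a $j$-cluster of $G_{j-1}\setminus F_j$, and $N(K)$, $E_K$ and $\Gamma_K$ refer to this graph. We distribute the weight of each edge of $G_{j-1}$ equally among its ends in $U_j$, if it has any. For an edge set $B$, let $w_K(B)$ be the weight that the vertices of $K$ receive from the edges of $B$. Set $f_K=w_K(F_j)$. Then $\sum_Kf_K=w(F_j)$.

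\paragraph{Step 2: Random Deletions.} For every cluster $K$, we compute an exhaustive family of at most $q$ sets for $(\Gamma_K,N(K))$, using Observation~\ref{obs:tw} and Lemma~\ref{lem:exh}. We \emph{buy} each set $B$ of the family independently, with probability
\[
\min\{1,\ 2f_K/w(B)\},
\]
which we take to be $1$ if $B=\emptyset$. The graph $G_j$ is obtained from $G_{j-1}$ by deleting $F_j$ and all the bought sets.

\medskip
After round $r$, the set $Y_r$ is empty, so $G_r$ has treewidth less than $t+h$ by Observation~\ref{obs:tw}. We use Theorem~\ref{thm:als} to delete from $G_r$ an optimal edge set, of weight $\opt(G_r)$, that brings it into $\cset$. The output $F$ consists of all edges deleted at any stage. The algorithm is efficient, and $G\setminus F$ belongs to $\cset$ and has treewidth less than $t+h$. It remains to bound $w(F)$.

\subsection{Separating a Graph of the Class}

We first show that an optimal solution can be cheaply extended to a separating set. Define
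\[
\delta_j=\frac{2d(V_j)}{k}+h^2b\,\theta_j|Y_j| .
\]
By~\eqref{eq:hubs} and the choice of $R$,
\begin{equation}\label{eq:errors}
\sum_j\delta_j\le\frac{4W}{k}+\frac{4h^2bW}{R}=\frac{6W}{k}.
\end{equation}

\begin{lemma}\label{lem:exist}
If $G_{j-1}\setminus S\in\cset$, then there is an edge set $D$ with $w(D)\le\delta_j$ such that $S\cup D$ is separating in round $j$.
\end{lemma}
\begin{proof}
Let $P=G_{j-1}\setminus S$. Contract every $(j-1)$-cluster of $P$ to a single vertex. Let $P'$ be the resulting simple graph, and let $Z$ be the set of contracted vertices, which is empty if $j=1$. Then $P'\in\cset$, the set $Z$ is independent, and every vertex of $Z$ has at most $h$ neighbors.

Let $J=P'[V_j\cup Z]$. An edge of $J$ represents a set of edges of $P$, each with an end in $V_j$. So all edges of $J$ together represent weight at most $d(V_j)$. Apply Theorem~\ref{thm:devos} to $J$, and delete the class that represents the least weight. The resulting graph $J'$ has treewidth less than $b$. The set $D_1$ of edges of $P$ represented by the deleted class has $w(D_1)\le d(V_j)/k$.

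Call a connected vertex set of $J'$ \emph{bad} if it has more than $t$ vertices in $V_j$, or if it has more than $h$ neighbors in $Y_j$ in the graph $P'$. There are at most $|V_j|/t$ disjoint bad sets of the first kind. Suppose that there are $p$ disjoint bad sets of the second kind. Contracting them gives a bipartite minor of $P'$ with $p+|Y_j|$ vertices and at least $(h+1)p$ edges. Hence $(h+1)p\le h(p+|Y_j|)$, that is, $p\le h|Y_j|$. By Lemma~\ref{lem:ep}, some set $X\subseteq V_j\cup Z$ meets all bad sets and has
\[
|X|\le b\bigl(|V_j|/t+h|Y_j|\bigr).
\]

Obtain $Q\subseteq V_j$ from $X$ by replacing each vertex of $X\cap Z$ with its neighbors in $V_j$. Then $|Q|\le h|X|$. Let $D_2$ be the set of edges of $P$ incident on $Q$. By~\eqref{eq:levels},
\[
w(D_2)\le\theta_j|Q|\le\frac{\theta_j|V_j|}{kR^k}+h^2b\,\theta_j|Y_j|\le\frac{d(V_j)}k+h^2b\,\theta_j|Y_j| .
\]
So $D=D_1\cup D_2$ has weight at most $\delta_j$.

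The $j$-clusters of $P\setminus D$ correspond to the components of the graph obtained from $J'$ by deleting the edges incident on $Q$. A component that meets $X$ is a single vertex. Either this vertex is in $Q$, and the cluster has no hubs, or it is in $Z$, and the cluster has no vertex in $V_j$ and at most $h$ hubs. A component that avoids $X$ is not bad. Therefore $P\setminus D$ is $j$-separated.
\end{proof}

\subsection{Paying for a Round}

Fix a round $j$, and condition on $G_{j-1}$. This determines $F_j$ and the clusters. Let $S$ be an optimal solution for $G_{j-1}$, and define
\[
s_K=w_K(S),\qquad \Phi=\sum_K\min\{s_K,\,2f_K\}.
\]
The next two lemmas bound the cost of the round from above, and the decrease of the optimum from below, in terms of $\Phi$.

\begin{lemma}\label{lem:cost}
$w(F_j)\le2(\Phi+\delta_j)$.
\end{lemma}
\begin{proof}
It suffices to exhibit a separating set of weight at most $\Phi+\delta_j$. Let $\aset$ be the set of clusters with $s_K\le2f_K$. Let $A$ be their union, and let $\bar A=U_j\setminus A$. Define $F'$ as the union of the following three sets:
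\begin{itemize}
\item the edges of $F_j$ that have an end in $\bar A$;
\item the edges of $S$ that have an end in $A$ and no end in $\bar A$;
\item the set $D$ from Lemma~\ref{lem:exist}.
\end{itemize}
An edge of the first set gives at least half of its weight to $\bar A$. An edge of the second set gives all of its weight to $A$. Hence
\[
w(F')\le\sum_{K\notin\aset}2f_K+\sum_{K\in\aset}s_K+\delta_j=\Phi+\delta_j .
\]

An edge between $A$ and $\bar A$ joins two different clusters, so it lies in $F_j$, and hence in $F'$. Thus every $j$-cluster $K'$ of $G_{j-1}\setminus F'$ lies inside $A$ or inside $\bar A$.

If $K'\subseteq\bar A$, then no remaining edge incident on $K'$ belongs to $F_j$. So $K'$ is contained in a cluster $K$, and its hubs are among those of $K$. If $K'\subseteq A$, then no remaining edge incident on $K'$ belongs to $S\cup D$. The same conclusion then holds with a $j$-cluster of $G_{j-1}\setminus(S\cup D)$ in place of $K$. In both cases $K'$ has at most $t$ vertices in $V_j$ and at most $h$ hubs, so $F'$ is separating.
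\end{proof}

\begin{lemma}\label{lem:gain}
$\opt(G_{j-1})-\E[\opt(G_j)]\ge\Phi$.
\end{lemma}
\begin{proof}
The sets $E_K$ are pairwise disjoint, and they are disjoint from $F_j$. Put $S_K=S\cap E_K$. Since $\Gamma_K\setminus S_K$ is a subgraph of $G_{j-1}\setminus S$, it belongs to $\cset$. So the exhaustive family of $K$ contains a set $B_K$ that replaces $S_K$. Call $K$ \emph{lucky} if $B_K$ is bought.

Start with the graph $G_{j-1}\setminus(F_j\cup S)$, which is in $\cset$. For each lucky cluster in turn, restore the edges of $S_K$ and delete those of $B_K$. At each step, the current graph without the vertices of $K$ is a context for $(\Gamma_K,N(K))$, so the graph stays in $\cset$. All the sets $B_K$ used here have been deleted in $G_j$. It follows that
\[
\opt(G_j)\le w(S)-w(S\cap F_j)-\sum_{K\text{ lucky}}w(S_K).
\]

Since $w(B_K)\le w(S_K)$, the probability of buying $B_K$ satisfies
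\[
\Pr[K\text{ is lucky}]\cdot w(S_K)\ge\min\{w(S_K),\,2f_K\}.
\]
Moreover, $s_K=w_K(S\cap F_j)+w(S_K)$, because an edge of $E_K$ gives all of its weight to $K$. Therefore
\[
\opt(G_{j-1})-\E[\opt(G_j)]\ge\sum_K\Bigl(w_K(S\cap F_j)+\min\{w(S_K),2f_K\}\Bigr)\ge\Phi. \qedhere
\]
\end{proof}

We can now complete the proof of Theorem~\ref{thm:main}. Each set in the family of a cluster $K$ contributes at most $2f_K$ to the expected cost of Step~2. By Lemmas~\ref{lem:cost} and~\ref{lem:gain}, the expected weight deleted in round $j$ is therefore at most
\[
(2q+1)\,w(F_j)\le c\,\bigl(\opt(G_{j-1})-\E[\opt(G_j)]+\delta_j\bigr).
\]
We remove the conditioning, sum over the rounds, and add the costs of the first and last stages. Using~\eqref{eq:errors} and $c\ge1$,
\[
\E[w(F)]\le\frac{2W}k+c\,\bigl(\opt(G_0)-\E[\opt(G_r)]\bigr)+\frac{6cW}k+\E[\opt(G_r)]\le c\cdot\opt(G)+\eps W .
\]

Finally, $w(F)\ge0$ and $c\cdot\opt(G)+\eps W\le(c+1)W$. By Markov's inequality, one run has $w(F)\le c\cdot\opt(G)+2\eps W$ with probability at least $\eps/(c+2)$. We repeat the algorithm $O(c\,\eps^{-1}\log n)$ times, keep the lightest output, and rescale $\eps$. This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:planar}. \qed

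\section{Hardness of Maximum Planar Subgraph}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. We reduce from Feige's instances of Maximum Coverage, in the following form.

\begin{theorem}[Feige~{\cite[Section 5]{Feige}}]\label{thm:feige}
For every $\eta>0$ there are integers $\kappa$ and $\ell$ for which the following problem is NP-hard. We are given a set $U$ and $m$ groups of subsets $S_{g,1},\ldots,S_{g,\ell}\subseteq U$, for $1\le g\le m$. Each subset has size at most $|U|/m$, and each element lies in subsets of at most $\kappa$ groups. The task is to distinguish between two cases:
\begin{itemize}
\item[] {\sc Yes}: $U$ can be covered by choosing one subset from each group.
\item[] {\sc No}: any $m$ of the subsets cover at most $(1-1/e+\eta)|U|$ elements.
\end{itemize}
\end{theorem}

In Feige's construction, a group is a question to one of $\kappa$ provers, and its subsets correspond to the possible answers. We may assume that $m\ge\ell^2/\eta^2$, since smaller instances can be solved by enumeration.

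\subsection{The Construction}

Fix $\eta<1$ and a prime $p\ge12\ell/\eta$. For $\lambda=(\alpha,\beta)\in\mathbb F_p^2$ and $1\le i\le\ell$, write $\lambda(i)=\alpha+i\beta$. For every group $g$ we create two kinds of \emph{hubs}:
\begin{itemize}
\item a \emph{slot} $x_{g,\lambda}$ for every $\lambda\in\mathbb F_p^2$;
\item a \emph{port} $y_{g,i,\xi}$ for every $1\le i\le\ell$ and $\xi\in\mathbb F_p$.
\end{itemize}
There are $m\ell p$ ports, and at most $2mp^2$ hubs in total. We call $\{x_{g,\lambda},\,y_{g,i,\lambda(i)}\}$ the \emph{proper pair} of the slot $x_{g,\lambda}$ with label $i$. Two points determine at most one line, so two distinct ports form proper pairs with at most one common slot.

For $u\in U$, let $I(u)$ be the set of groups that have a subset containing $u$. We create $p^{2\kappa}\lceil2mp^2/\eta\rceil$ \emph{clients} for $u$, and distribute them evenly among all tuples $(\lambda_g)_{g\in I(u)}$ of elements of $\mathbb F_p^2$. For every $g$ and $i$ with $u\in S_{g,i}$, a client of $u$ with tuple $(\lambda_g)$ is adjacent to both hubs of the proper pair of $x_{g,\lambda_g}$ with label $i$.

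There are no other edges, so the graph $G$ is bipartite, and it has polynomial size. If $N$ denotes the number of clients, then there are at most $\eta N$ hubs.

\subsection{The {\sc Yes} Case}

Suppose that the subsets $S_{g,i(g)}$ cover $U$. For each slot of group $g$, select its proper pair with label $i(g)$. The selected pairs form a forest of stars on the hubs. Every client is adjacent to both hubs of some selected pair, and it keeps these two edges. The resulting subgraph is obtained from a forest by replacing edges with parallel paths of length two. It is planar and has $2N$ edges.

\subsection{The {\sc No} Case}

Let $P$ be a planar subgraph of $G$, and let $N_2$ be the number of clients of degree at least two in $P$. These clients and the hubs induce a bipartite planar graph, which has at most $2(N_2+\eta N)$ edges. Hence
\begin{equation}\label{eq:count}
|E(P)|\le N+N_2+2\eta N .
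\end{equation}

For each of these $N_2$ clients, keep two of its edges and suppress the client. After merging parallel edges, we obtain a simple planar graph $H$ on the hubs. Say that a pair of hubs \emph{serves} a client if both hubs are adjacent to it in $G$. Then $N_2$ is at most the number of clients served by edges of $H$.

We bound the probability that a uniformly random client is served. Such a client is obtained by choosing $u\in U$ and all the $\lambda_g\in\mathbb F_p^2$ uniformly and independently.

\paragraph{Pairs that are not proper.} Consider first two ports $y_{g,i,\xi}$ and $y_{g',i',\xi'}$. If $(g,i)=(g',i')$, they serve no client. Otherwise, the events $u\in S_{g,i}$, $\lambda_g(i)=\xi$ and $\lambda_{g'}(i')=\xi'$ are independent, and all three are needed. So the pair serves the client with probability at most $1/(mp^2)$. The graph $H$ has at most $3m\ell p$ edges between ports, which contribute at most $3\ell/p$ in total.

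Next consider a slot $x_{g,\lambda}$ and a hub of another group. To be served, the client needs $g\in I(u)$ and $\lambda_g=\lambda$, and an independent event of probability at most $1/p$ for the other group. This has probability at most $\ell/(mp^3)$. Since $H$ has at most $6mp^2$ edges, such pairs contribute at most $6\ell/p$.

Finally, a slot and a hub of the same group serve no client unless they form a proper pair.

\paragraph{Proper pairs.} We claim that $H$ has at most $mp^2+3m\ell p$ proper edges. Consider the subgraph formed by these edges, and contract every non-isolated slot into one of its neighbors. A slot of degree $a$ leaves $a-1$ edges between ports. All these edges are distinct, because two ports share at most one slot. They form a simple planar graph on the ports, so there are at most $3m\ell p$ of them. The claim follows, since at most $mp^2$ edges were contracted.

Given the values $\lambda_g$, \emph{select} the subset $S_{g,i}$ if the proper pair of $x_{g,\lambda_g}$ with label $i$ is an edge of $H$. The client is served by a proper edge exactly when $u$ lies in a selected subset. Let $T$ be the number of selected subsets. By the claim, $\E[T]\le m(1+3\ell/p)$. Also, $T$ is a sum of $m$ independent variables with values in $[0,\ell]$, one for each group, so its standard deviation is at most $\ell\sqrt m$. Consequently,
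\[
\E[\max\{T-m,0\}]\le\frac{3m\ell}p+\ell\sqrt m .
\]
Any $m$ of the selected subsets cover at most a $1-1/e+\eta$ fraction of $U$, and each further subset adds at most $1/m$. So a proper edge serves the client with probability at most $1-1/e+\eta+3\ell/p+\ell/\sqrt m$.

\medskip
Adding the three contributions gives
\[
\frac{N_2}{N}\le1-\frac1e+\eta+\frac{12\ell}p+\frac{\ell}{\sqrt m}\le1-\frac1e+3\eta .
\]
By~\eqref{eq:count}, every planar subgraph has at most $(2-1/e+5\eta)N$ edges, whereas in the {\sc Yes} case there is one with $2N$ edges. Taking $\eta$ small enough proves Theorem~\ref{thm:hard}. \qed

\begin{remark}\label{rem:linear}
Fix a small $\eta$. Every client has degree at most $\kappa(\ell+1)$, so the gap between the two cases is at least $\gamma|E(G)|$ for an absolute constant $\gamma>0$. Given a fixed $\delta>0$, add a disjoint path to $G$ so that the original edges form a $\delta$ fraction of all edges, up to rounding. The new graph can be planarized by deleting a $\delta$ fraction of its edges. Yet it is NP-hard to determine its optimum to within an $\Omega(\delta)$ fraction of its edges. Thus the dependence on $\delta$ in Corollary~\ref{cor:mps} is optimal up to a constant factor, unless NP has randomized polynomial-time algorithms.
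\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:exh}}

\paragraph{General classes.} Fix a monadic second-order sentence that defines $\cset$, and let $a$ be its quantifier rank. Order the vertices of $N$ and treat them as constants. The \emph{type} of a set $S\subseteq E(\Gamma)$ is the collection of sentences of rank at most $a$ that hold in $\Gamma\setminus S$ with these constants. We use three standard facts~\cite{CE}:
\begin{itemize}
\item the number of types is bounded by a function of $a$ and $h$;
\item having a given type is a monadic second-order property of $S$;
\item for every context $M$, the type of $S$ determines whether $(\Gamma\setminus S)\cup M$ satisfies a given sentence of rank at most $a$.
\end{itemize}
For each type that occurs, compute a minimum-weight set of that type by Theorem~\ref{thm:als}. This set replaces every set of the same type. The resulting family is therefore exhaustive, and its size does not depend on $\tau$.

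\paragraph{Planar graphs.} If $|N|\le1$, then $(\Gamma\setminus S)\cup M$ is planar exactly when both parts are planar, so a minimum planarizing set of $\Gamma$ suffices. Suppose that $N=\{u,v\}$. Using Theorem~\ref{thm:als}, compute three minimum-weight sets:
\begin{itemize}
\item $B_1$, such that $\Gamma\setminus B_1$ is planar and has no $u$--$v$ path;
\item $B_2$, such that $(\Gamma\setminus B_2)+uv$ is planar;
\item $B_3$, such that $\Gamma\setminus B_3$ is planar.
\end{itemize}
Let $\Gamma\setminus S$ be planar, and let $M$ be any context for which $(\Gamma\setminus S)\cup M$ is planar. In particular, $M$ is planar. There are three cases, and the case depends only on $S$.

If $\Gamma\setminus S$ has no $u$--$v$ path, then $w(B_1)\le w(S)$. Each component of $\Gamma\setminus B_1$ meets $M$ in at most one vertex, so $(\Gamma\setminus B_1)\cup M$ is planar.

If $\Gamma\setminus S$ has a $u$--$v$ path and $(\Gamma\setminus S)+uv$ is planar, then $w(B_2)\le w(S)$. Contracting the path shows that $M+uv$ is planar. Gluing two planar graphs along an edge preserves planarity, so $(\Gamma\setminus B_2)\cup M$ is planar.

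In the remaining case, $(\Gamma\setminus S)+uv$ is not planar, so $M$ has no $u$--$v$ path. We have $w(B_3)\le w(S)$, and each component of $M$ meets $\Gamma$ in at most one vertex. So $(\Gamma\setminus B_3)\cup M$ is planar.

Hence $\{B_1,B_2,B_3\}$ is exhaustive. \qed

\end{document}
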